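\documentclass[12pt,a4paper]{amsart}

\usepackage{amssymb,amsfonts,latexsym}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\numberwithin{equation}{section}

\newcommand{\mQ}{\mathbb{Q}}
\newcommand{\mZ}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\mV}{\mathcal{V}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\ra}{\rightarrow}
\newcommand{\ram}{\operatorname{ram}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Hom}{\operatorname{Hom}}

\begin{document}

\title{On minimal ramification and derived length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A finite nilpotent group $G$ with $d$ generators is expected to occur as a Galois group over $\mQ$ with only $d$ ramified primes. This is known for semiabelian groups, whereas the general bounds can be as large as a constant multiple of $\log|G|$. We show that $(d+1)\ell-1$ primes suffice for every nilpotent group of odd order and derived length $\ell$. Thus $O(d\log\log|G|)$ primes always suffice, and for groups of bounded derived length the expectation is correct up to a constant factor. We prove the corresponding bound over every number field.
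\end{abstract}

\maketitle

\section{introduction}

The minimal ramification problem asks how few primes can ramify in a Galois extension with a prescribed group. For a number field $K$ and a finite group $G$, let $\ram_K(G)$ be the least number of ramified primes in a tamely ramified $G$-extension of $K$. If $G$ is nilpotent then $\ram_\mQ(G)$ is at least $d(G)$, the minimal number of generators of $G$, and equality is expected (see \cite{P}, \cite{BM}). Equality was proved for semiabelian $p$-groups by Kisilevsky and Sonn \cite{KS} and Neftin \cite{N}, and for semiabelian nilpotent groups in \cite{KNS}. It was asserted for all nilpotent groups of odd order in \cite{CV}, but the proof is flawed (see \cite{P}).

For general groups the upper bounds are far from $d(G)$. The method of Scholz and Reichardt gives $\ram_\mQ(G)\leq n$ for a group of odd order $p^n$ (see \cite{Se}). If $G$ has class $c$ and lower central series $\gamma_i(G)$, Plans \cite{P} refined this to
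\begin{equation}\label{plans.equ}
\ram_\mQ(G)\leq d(G)+\sum_{i=2}^{c-1}d\big(\gamma_i(G)/\gamma_{i+1}(G)\big).
\end{equation}
These bounds were extended to number fields by Geyer and Jarden \cite{GJ} and by Markin and Ullom \cite{MU}, and Rabayev \cite{R} obtained the bound $3\log|G|$ for all groups of odd order. All of them are unbounded already on metabelian $p$-groups with two generators. We shall prove:

\begin{thm}\label{main.thm}
Let $G$ be a non-trivial nilpotent group of odd order, with $d=d(G)$, derived length $\ell$ and class $c$. Then:
\begin{enumerate}
\item $\ram_\mQ(G)\leq (d+1)\ell-1$,
\item $\ram_\mQ(G)\leq d+6d\,\lceil \log c/\log(d+1)\rceil$.
\end{enumerate}
\end{thm}

Since $\ell\leq 1+\log_2c$, the bound $n$ for groups of order $p^n$ is replaced by $(d+1)(1+\log_2 n)$. For example, let $G$ be the free group on two generators of class $100$ and prime exponent $p>100$. The right hand side of (\ref{plans.equ}) exceeds $10^{27}$, while Theorem \ref{main.thm} gives $20$.

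Theorem \ref{main.thm} is the case $K=\mQ$ of the following theorem. Let $s(K)$ be the sum of the unit rank of $K$ and the minimal number of generators of its class group, so that $s(\mQ)=0$.

\begin{thm}\label{general.thm}
Let $K$ be a number field and $G$ a non-trivial nilpotent group whose order is prime to the number of roots of unity in $K$. Let $d,\ell,c$ be as above and $m=d+s(K)$. Then
$$\ram_K(G)\leq d+\min\Big\{(m+1)(\ell-1),\ 6m\Big\lceil\frac{\log c}{\log(m+1)}\Big\rceil\Big\}.$$
The bound is achieved by an extension in which every ramified prime has residue degree one.
\end{thm}

We do not prove the equality $\ram_\mQ(G)=d(G)$, and the method does not apply to groups of even order.

The proof uses presentations in the style of Koch \cite{Ko}. Each ramified prime $v$ contributes an inertia generator $x_v$ and a word $y_v$ which represents Frobenius, and we look for an epimorphism onto $G$ that kills every $y_v$. An auxiliary prime $u$ can be used to correct the earlier words, but it brings a new equation $y_u=1$. The main point is to choose $u$ so that this equation can be solved for $x_u$ at all later stages. Over $\mQ$ the number of remaining equations then stays equal to $d$, and we show that $d+1$ primes correct them across an entire abelian factor of $G$.

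Several ingredients come from earlier work. The set $T$ of Lemma \ref{exceptional.lem} is an exceptional set as in \cite{GJ}. Proposition \ref{add.prop} refines the construction of \cite{KS}, which obtains a cyclic module from one new prime, by the usual combination of Poitou--Tate duality and Chebotarev's theorem. The idea of cancelling the uncontrolled behaviour of a prime at itself by further primes is the doubling method of Khare, Larsen and Ramakrishna \cite{KLR}. Lemma \ref{selection.lem} is a variant of a combinatorial principle of Smith \cite{Sm}, which Demeio \cite{D} has applied to the Grunwald problem. Adding primes while keeping generators and relations under control is also the strategy of \cite{HMR}, and our way of doing so is modelled on $\pm1$-surgery along a knot.

\section{Properties of Koch systems}

Fix $K$ and $G$ as in Theorem \ref{general.thm}, and let $e$ be the exponent of $G$. Then $e$ is odd, and $\mu_p\not\subseteq K$ for all $p\mid e$. Let $\mV$ be the variety of groups of class at most $c$ and exponent dividing $e$. For a finite set $S$, let $F_S$ be the free group of $\mV$ on generators $x_v$, $v\in S$. It is a finite nilpotent group with abelianization $(\mZ/e)^S$. We write $a^b=b^{-1}ab$ and $[a,b]=a^{-1}a^b$.

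Let $G_K$ be the absolute Galois group of $K$, and $D_v\geq I_v$ a decomposition group and its inertia group at a prime $v$. We call $v$ {\it good} if its norm is $1$ modulo $e$. A {\it local pair} at a good prime $v$ consists of an element $\tau\in I_v$ that generates tame inertia and a Frobenius element $\varphi\in D_v$, for some choice of $D_v$. By the structure of the tame quotient of $D_v$, evaluation at $(\tau,\varphi)$ identifies the homomorphisms from $D_v$ to a finite group $E\in\mV$ with the commuting pairs in $E$. Infinite places play no role since $e$ is odd.

\begin{lem}\label{lift.lem}
Let $E\in\mV$ be finite, $A\lhd E$ abelian and $\rho:G_K\ra E/A$ a homomorphism. View $A$ as a $G_K$-module via $\rho$ and let $A^\vee=\Hom(A,\mu_e)$. Let $M$ be the compositum of $K(\mu_e)$ and the fixed field of $\ker\rho$. Then:
\begin{enumerate}
\item the restriction $H^1(K,A^\vee)\ra H^1(M,A^\vee)$ is injective,
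\item if $\rho|_{D_v}$ lifts to $E$ for every $v$, then $\rho$ lifts to $E$.
\end{enumerate}
\end{lem}
\begin{proof}
\begin{enumerate}
\item The group $\Pi=\Gal(M/K)$ is nilpotent. Fix $p\mid e$ and let $\Pi_0$ be its Hall $p'$-subgroup. Since $E$ is nilpotent, $\Pi_0$ acts trivially on the $p$-part $A_p$. Since $1<[K(\mu_p):K]<p$, it acts non-trivially on $\mu_p$. Hence $A_p^\vee$ has no non-trivial $\Pi_0$-invariants. As $|\Pi_0|$ is prime to $p$, inflation-restriction gives $H^1(\Pi,A_p^\vee)=0$.
\item By Chebotarev's theorem and part (1), a class in $H^1(K,A^\vee)$ which is everywhere locally trivial is trivial. By Poitou--Tate duality \cite[8.6.7]{NSW} the same holds in $H^2(K,A)$. The obstruction to lifting $\rho$ is a class in $H^2(K,A)$ \cite[3.5.9]{NSW}, and it is locally trivial by assumption.\qedhere
\end{enumerate}
\end{proof}

\begin{lem}\label{exceptional.lem}
There is a set $T$ of at most $s(K)$ good primes with the following property. Let $p\mid e$ and let $\chi_v:D_v\ra\mZ/p$, $v\notin T$, be characters, almost all unramified. Then there is a character $\chi:G_K\ra\mZ/p$ which agrees with $\chi_v$ on $I_v$ for all $v\notin T$.
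\end{lem}
\begin{proof}
Let $V_p\leq K^\times/K^{\times p}$ consist of the classes all of whose valuations are divisible by $p$. Then $\dim_{\F_p}V_p\leq s(K)$. By Lemma \ref{lift.lem}.(1) with $E=A=\mZ/p$, a non-trivial $a_p\in V_p$ is not a $p$-th power in $K(\mu_e)$. For distinct $p$ the extensions $K(\mu_e,\sqrt[p]{a_p})/K(\mu_e)$ have coprime degrees. So, given at most one non-trivial $a_p$ for each $p\mid e$, there is a good prime at which no $a_p$ is a local $p$-th power. After at most $s(K)$ such choices we obtain a set $T$ for which all the maps $V_p\ra\prod_{v\in T}K_v^\times/K_v^{\times p}$ are injective.

Let $C_K$ be the id\`ele class group. We claim that $\prod_{v\notin T}\mO_v^\times/\mO_v^{\times p}$ injects into $C_K/C_K^p$. Indeed, suppose that a unit id\`ele with trivial components at $T$ and at infinity is $a\in K^\times$ times a $p$-th power. Then $a$ represents an element of $V_p$ and is a local $p$-th power at $T$. Hence $a\in K^{\times p}$, proving the claim. Every character of this compact subgroup extends to $C_K/C_K^p$, and the lemma follows by class field theory.
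\end{proof}

We fix such a set $T$. For $K=\mQ$ it is empty.

\begin{defn}
Let $S$ be a finite set of good primes disjoint from $T$. A {\it Koch system} on $S$ is a family $(x_v,y_v)_{v\in S\cup T}$ of pairs in $F_S$, in which $x_v$ is the free generator for $v\in S$ and an arbitrary element for $v\in T$.

Let $R$ be the normal closure of the commutators $[x_v,y_v]$, and let $N\lhd F_S$. The system is {\it realizable modulo $N$} if there are a homomorphism $\rho:G_K\ra F_S/RN$, unramified outside $S\cup T$, and local pairs $(\tau_v,\varphi_v)$ such that
$$(\rho(\tau_v),\rho(\varphi_v))=\begin{cases}(x_v,y_v)&\text{for }v\in S,\\ (y_v,x_v)&\text{for }v\in T.\end{cases}$$
It is {\it realizable} if this holds with $N=1$.
\end{defn}

The order is reversed at $T$ so that $y_v$ is always the element we wish to kill. Since the elements $\tau_v$ fix $\mu_e$, the map $\rho$ is surjective even after restriction to $G_{K(\mu_e)}$.

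\begin{lem}\label{basic.lem}
Let $(x_v,y_v)$ be a Koch system on $S$. If it is realizable, then:
\begin{enumerate}
\item an epimorphism $g:F_S\ra G$ with $g(y_v)=1$ for all $v\in S\cup T$ gives a tame $G$-extension of $K$, unramified outside $S$, in which the primes of $S$ have residue degree one,
\item for $u\in S$, setting $x_u=1$ and discarding $y_u$ gives a realizable system on $S\setminus\{u\}$,
\item for $u\in S$ and $k\in\mZ$, replacing $y_u$ by $y_ux_u^k$ gives a realizable system.
\end{enumerate}
If the system is only assumed to be realizable modulo $N$, then:
\begin{enumerate}
\item[(4)] there is a realizable system $(x_v',y_v')$ on $S$ with $x_v'\in x_vN$ and $y_v'\in y_vN$ for all $v\in S\cup T$.
\end{enumerate}
\end{lem}
\begin{proof}
\begin{enumerate}
\item The map $g$ kills $R$. The epimorphism $g\circ\rho$ kills $\tau_v$ for $v\in T$ and $\varphi_v$ for $v\in S$.
\item Compose $\rho$ with the map induced by $x_u\mapsto1$. The result is unramified at $u$.
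\item The subgroup $R$ does not change, and $(\tau_u,\varphi_u\tau_u^k)$ is a local pair.
\item We use induction on $|N|$. If $N\neq1$, choose $N_1\lhd F_S$ of prime index $p$ in $N$ with $[N,F_S]\leq N_1$. The kernel $Z$ of $F_S/RN_1\ra F_S/RN$ is central of order dividing $p$. For $v\in S\cup T$ the elements $x_v,y_v$ commute in $F_S/RN_1$, so they define a lift $\psi_v$ of $\rho|_{D_v}$. At every other prime choose an unramified lift $\psi_v$. By Lemma \ref{lift.lem}.(2), $\rho$ has a lift $\rho_1:G_K\ra F_S/RN_1$. On $D_v$ it differs from $\psi_v$ by a character with values in $Z$. By Lemma \ref{exceptional.lem} we may twist $\rho_1$ so that it agrees with $\psi_v$ on $I_v$ for all $v\notin T$.

Now $\rho_1$ is unramified outside $S\cup T$, and $\rho_1(\tau_v)=x_v$ for $v\in S$. Its remaining values on the local pairs are the required ones up to elements of $N$. Multiply the corresponding members of the system by these elements. The commutators $[x_v,y_v]$ do not change modulo $N_1$, since $N/N_1$ is central in $F_S/N_1$. Hence the new system is realizable modulo $N_1$.\qedhere
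\end{enumerate}
\end{proof}

The next proposition contains all the remaining arithmetic. It says that the terms which are linear in a new generator can be prescribed freely in the old words.

\begin{prop}\label{add.prop}
Let $(x_v,y_v)$ be a realizable system on $S$. Let $F$ be the free group of $\mV$ on the generators of $F_S$ and one more generator $x$, and let $N$ be the normal closure of $x$. Let $W\in F_S$, and let $\beta_v\in N$ for $v\in S\cup T$. Then there are a good prime $u\notin S\cup T$ and a realizable system $(x_v',y_v')$ on $S\cup\{u\}$ such that, identifying $x_u$ with $x$,
$$y_u'\in WN\qquad\text{and}\qquad y_v'\in y_v\beta_v[N,N]\quad\text{for all } v\in S\cup T.$$
\end{prop}
\begin{proof}
Let $E$ be the quotient of $F$ by the normal closure of $[N,N]$, $[x,W]$ and the commutators $[x_v,y_v\beta_v]$. Let $A$ and $a$ be the images of $N$ and $x$ in $E$. Then $A$ is abelian and $E/A=F_S/R$. The conjugates of $a$ generate $A$, and $W$ fixes $a$. Let $\rho:G_K\ra E/A$ realize the given system, and let $A^\vee$ and $M$ be as in Lemma \ref{lift.lem}.

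For $v\in S\cup T$ the commuting elements $x_v,y_v\beta_v$ of $E$ define a lift $\psi_v$ of $\rho|_{D_v}$. At every other place choose an unramified lift $\psi_v$. By Lemma \ref{lift.lem}.(2), $\rho$ has a lift $\rho_1:G_K\ra E$. Let $\Sigma$ be a finite set of places that contains $S\cup T$, the places above $e\infty$ and those ramified in $\rho_1$. For $v\in\Sigma$ write $\psi_v=\alpha_v\cdot\rho_1|_{D_v}$, where $\alpha_v:D_v\ra A$ is a cocycle. Let $\mH\leq H^1(K,A^\vee)$ be the finite group of classes unramified outside $\Sigma$. Using the local Tate pairings, define a character
$$\theta:\mH\ra\mQ/\mZ,\qquad \theta(\xi)=\sum_{v\in\Sigma}\langle\alpha_v,\xi\rangle_v.$$

Fix an embedding $\iota:\mu_e\ra\mQ/\mZ$. If $\sigma\in G_K$ fixes $a$ and $\mu_e$, then $\lambda_\sigma(\xi):=\iota(\xi(\sigma)(a))$ does not depend on the cocycle representing $\xi$, and so defines a character of $\mH$. For $\sigma\in G_M$ these characters form a group, which we claim is the full dual of $\mH$. Indeed, suppose that all of them kill $\xi$. Then $\xi(G_M)$ is a $G_K$-submodule of $A^\vee$ that annihilates $a$, and hence annihilates $A$. By Lemma \ref{lift.lem}.(1), $\xi=0$, proving the claim.

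Choose $\varphi\in G_{K(\mu_e)}$ with $\rho(\varphi)=W$. We have $\lambda_{\sigma\varphi}=\lambda_\sigma+\lambda_\varphi$ for $\sigma\in G_M$, so by the claim we may assume that $\lambda_\varphi=-\theta$. By Chebotarev's theorem there is a good prime $u\notin\Sigma$ with a Frobenius element $\varphi_u$ such that
$$\rho(\varphi_u)=W\qquad\text{and}\qquad\lambda_{\varphi_u}=-\theta.$$
By local duality there is a totally ramified character $\chi:D_u\ra\mZ/e$ such that $\langle\chi,\eta\rangle_u=\iota(\eta(\varphi_u))$ for all unramified $\eta\in H^1(K_u,\mu_e)$. Choose a generator $\tau_u$ of tame inertia with $\chi(\tau_u)=1$. As $D_u$ fixes $a$, the map $\alpha_u(\sigma)=a^{\chi(\sigma)}$ is a cocycle, and $\langle\alpha_u,\xi\rangle_u=\lambda_{\varphi_u}(\xi)$ for $\xi\in\mH$. Thus
$$\sum_{v\in\Sigma\cup\{u\}}\langle\alpha_v,\xi\rangle_v=0\qquad\text{for all }\xi\in\mH.$$
We apply the Poitou--Tate sequence for $\Sigma\cup\{u\}$, together with the fact that the unramified classes at $u$ are exact annihilators of each other \cite[8.6.10, 7.2.15]{NSW}. It gives a cocycle $\alpha:G_K\ra A$, unramified outside $\Sigma\cup\{u\}$, whose class equals that of $\alpha_v$ at each $v\in\Sigma$ and differs from that of $\alpha_u$ by an unramified class at $u$.

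The homomorphism $\rho_2=\alpha\cdot\rho_1$ is unramified outside $S\cup T\cup\{u\}$ and satisfies $\rho_2(\tau_u)=a$. In particular it is surjective. For $v\in S\cup T$ its restriction to $D_v$ is conjugate to $\psi_v$. After conjugating the local pair at $v$ by an element of $G_K$, we may therefore assume that $\rho_2$ takes on it the values prescribed by $(x_v,y_v\beta_v)$. Choose $y_u\in WN$ with image $\rho_2(\varphi_u)$. Then $[x,y_u]\equiv[x,W]$ modulo $[N,N]$. So the system formed by the pairs $(x_v,y_v\beta_v)$ and $(x,y_u)$ is realized by $\rho_2$ modulo $[N,N]$, and Lemma \ref{basic.lem}.(4) completes the proof.
\end{proof}

\section{Correcting a system}

Proposition \ref{add.prop} gives no control over the terms of $y_u$ that involve $x_u$, or over the terms of $y_v$ that involve $x_u$ twice. We shall cancel them against terms that involve several distinct new primes. To do so we first add many primes and then keep only a few. This requires two lemmas.

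Let $P$ be a finite set disjoint from $S$, and for $u\in P$ let $N_u$ be the normal closure of $x_u$ in $F_{S\cup P}$. A {\it letter} is an element $(x_u^{\pm1})^f$ with $u\in P$ and $f\in F_S$. A {\it bracket} is a letter or a formal iterated commutator of letters. Its {\it weight} is the number of its letters, and its {\it support} is the set of $u\in P$ that occur in it.

\begin{lem}\label{bracket.lem}
Fix a linear order on the subsets of $P$. Every $z\in N_u$ can be written as an ordered product $\prod_{Q\ni u}z_Q$, where $z_Q$ is a product of brackets with support $Q$. If $z\in[N_u,N_u]$, all these brackets can be taken to contain $u$ at least twice.
\end{lem}
\begin{proof}
Let $B_j$ be the group generated by the brackets of weight at least $j$ that contain $u$ at least once (resp.\ at least twice). It is normalized by $F_S$, and $[b,x]\in B_{j+1}$ for each of its generators $b$ and each letter $x$. Hence $B_j$ is normal in $F_{S\cup P}$, and all brackets centralize $B_j/B_{j+1}$. In the first case $B_1=N_u$. In the second case $B_1$ contains the commutator of any two brackets that contain $u$, and hence contains $[N_u,N_u]$.

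Suppose that $z$ has the required form modulo $B_j$. Modulo $B_{j+1}$ the discrepancy is a product of generators of $B_j$, each of which can be moved into the factor $z_Q$ with the same support. Since $B_{c+1}=1$, the lemma follows.
\end{proof}

Write $[n]=\{1,\ldots,n\}$. For $w\in X^n$ and $J\subseteq[n]$, let $w_J\in X^J$ be the projection of $w$.

\begin{defn}
A function on $X^n$ is {\it $(B,k)$-simple} if its value is determined by the values of at most $B$ functions, each of which takes at most $B$ values and depends on fewer than $k$ coordinates.
\end{defn}

\begin{lem}\label{selection.lem}
Let $n,B\geq1$, and for each non-empty $J\subseteq[n]$ let $\Omega_J$ be a non-empty finite set. Then there are a finite set $X$ and maps $\xi_J:X^J\ra\Omega_J$ with the following property. For every family of $(B,|J|)$-simple maps $\sigma_J:X^n\ra\Omega_J$, there is $w\in X^n$ such that $\xi_J(w_J)=\sigma_J(w)$ for all $J$.
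\end{lem}
\begin{proof}
Let $\kappa=|X|$ and $\delta>0$. A {\it cell} in $X^J$ is an intersection $\bigcap_{i\in J}D_i$, where membership in $D_i$ does not depend on the $i$-th coordinate. There are at most $2^{|J|\kappa^{|J|-1}}$ cells. Choose the values of $\xi_J$ independently and uniformly at random. For a given cell $D$ and $\omega\in\Omega_J$, Hoeffding's inequality shows that
\begin{equation}\label{cell.equ}
|D\cap\xi_J^{-1}(\omega)|\geq |D|/|\Omega_J|-\delta\kappa^{|J|}
\end{equation}
fails with probability at most $\exp(-2\delta^2\kappa^{|J|})$. So for large $\kappa$ we can fix maps $\xi_J$ that satisfy (\ref{cell.equ}) for all $D$ and $\omega$.

List the sets $J$ as $J_1,J_2,\ldots$ by non-decreasing size, and let $Z_i$ be the set of $w$ that satisfy the first $i$ equations. Partition $X^n$ according to the values of $\xi_{J_1},\ldots,\xi_{J_{i-1}}$ and of the functions that determine $\sigma_{J_1},\ldots,\sigma_{J_i}$. There are at most $B':=B^{2^nB}\prod_J|\Omega_J|$ parts. The set $Z_{i-1}$ is a union of parts, and $\sigma_{J_i}$ is constant on each part. Each function used in the partition is independent of some coordinate in $J_i$. Hence, once the coordinates outside $J_i$ are fixed, each part is a cell. By (\ref{cell.equ}),
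$$|Z_i|\geq|Z_{i-1}|/|\Omega_{J_i}|-B'\delta\kappa^n.$$
If $\delta$ was chosen with $2^nB'\delta<\prod_J|\Omega_J|^{-1}$, the last set $Z_i$ is non-empty.
\end{proof}

\begin{prop}\label{correct.prop}
Let $(x_v,y_v)$ be a realizable system on $S$ and $g:F_S\ra H$ an epimorphism. Let $L\lhd H$ have class at most $r$, where $r\geq1$, and contain $g(y_v)$ for all $v\in S\cup T$. Let $n>r$, and let $a_1,\ldots,a_n\in L$ be such that any $n-r$ of them generate $L$ as a normal subgroup of $H$.

Then there is a realizable system $(x_v',y_v')$ on a set $S'=S\sqcup\{u_1,\ldots,u_n\}$ such that:
\begin{enumerate}
\item the extension $g':F_{S'}\ra H$ of $g$ with $g'(x_{u_i})=a_i$ kills $y_v'$ for all $v\in S'\cup T$,
\item modulo $[F_{S'},F_{S'}]$ one has $y'_{u_j}\in F_S\,x_{u_j}^{-1}$ for all $j$, and $y_v'\equiv y_v$ for all $v\in S$ with $g(y_v)=1$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $L_1=[L,H]$ and $L_k=\gamma_k(L)$ for $k\geq2$, so that $L_{r+1}=1$. Choose $W_j\in F_S$ with $g(W_j)=a_j$. Since the $a_i$ generate $L/L_1$, we can choose integers $b_{vi}$ with
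\begin{equation}\label{first.equ}
g(y_v)\prod_{i=1}^n a_i^{b_{vi}}\in L_1\qquad\text{for all }v\in S\cup T.
\end{equation}
We take $b_{vi}=0$ whenever $g(y_v)=1$. The rest of the proof has four parts.

\medskip\noindent{\it (a) The available corrections.}
For $I\subseteq[n]$ of size $k$, $1\leq k\leq r$, define a subgroup $C_I\leq L_k$ as follows. If $I=\{i\}$, it is generated by the commutators $[a_i,h]$, $h\in H$. If $k\geq2$, it is generated by the commutators $[a_{i_1}^{h_1},\ldots,a_{i_k}^{h_k}]$ with $\{i_1,\ldots,i_k\}=I$ and $h_1,\ldots,h_k\in H$. We claim that for every $J\subseteq[n]$ with $|J|\leq1$,
\begin{equation}\label{span.equ}
L_k=L_{k+1}\prod_{|I|=k,\ I\cap J=\emptyset}C_I.
\end{equation}
For $k=1$, the groups $C_{\{i\}}$ are normal in $H$. Modulo their product over $i\notin J$, the normal generators $a_i$, $i\notin J$, of $L$ are central, which gives the claim. For $k\geq2$, the group $L_k/L_{k+1}$ is generated by the commutators $[l_1,\ldots,l_k]$, $l_i\in L$, and these are multilinear. Expand $l_1$ in conjugates of the $a_i$ with $i\notin J$. In a resulting term that involves $a_{i_1}$, expand $l_2$ in conjugates of the $a_i$ with $i\notin J\cup\{i_1\}$, and so on. At most $|J|+k-1\leq r$ indices have to be avoided at any time, so (\ref{span.equ}) follows.

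We have one equation to solve for each $\nu$ in the disjoint union $(S\cup T)\sqcup[n]$. Put $J_\nu=\emptyset$ for $\nu\in S\cup T$, and $J_\nu=\{j\}$ for $\nu=j\in[n]$. From now on $(\nu,I)$ in the notation $\xi_{\nu,I}$ runs over the pairs with $1\leq|I|\leq r$ and $I\cap J_\nu=\emptyset$. Apply Lemma \ref{selection.lem} with
$$\Omega_J=\prod_{(\nu,I):\ I\cup J_\nu=J}C_I,\qquad B=|L|+(|S\cup T|+n)(n+1)2^n,$$
where the product is cartesian. We obtain a set $X$ and maps $\xi_{\nu,I}:X^{I\cup J_\nu}\ra C_I$, which we also regard as functions on $X^n$.

\medskip\noindent{\it (b) Adding the primes.}
We shall add a set $P$ of primes $u(i,t)$, $i\in[n]$, $t\in X$, in order of non-decreasing $i$. For each $(\nu,I)$ and $w\in X^{I\cup J_\nu}$, write $\xi_{\nu,I}(w)$ as a product of the generators of $C_I$ and their inverses. In this expression replace $a_i$ by $x_{u(i,w_i)}$, and each element $h$ by a preimage in $F_S$. Call the resulting word $\omega_{\nu,I,w}$. It lies in the commutator subgroup, and in $N_{u(i,w_i)}$ for every $i\in I$. We say that this word {\it belongs to} the prime $\nu$ if $\nu\in S\cup T$, and to the prime $u(j,w_j)$ if $\nu=j$. It is {\it due} when the last of the primes $u(i,w_i)$, $i\in I\cup J_\nu$, is added.

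To add $u=u(i,t)$, apply Proposition \ref{add.prop} to the current system with the following data:
\begin{itemize}
\item $W$ is $W_i$ times the words now due that belong to $u$,
\item for $v\in S\cup T$, $\beta_v$ is $x_u^{b_{vi}}$ times the words now due that belong to $v$,
\item for an earlier $v\in P$, $\beta_v$ is the product of the words now due that belong to $v$.
\end{itemize}
In these products the words are arranged according to a fixed order on the sets $I$. The data are admissible: $W$ involves only earlier primes, and each $\beta_v$ lies in the normal closure of $x_u$. The word of each earlier prime $v$ is thereby multiplied by $\beta_vz_{v,u}$, for some $z_{v,u}\in[N_u,N_u]$. The word of $u$ is $Wz_{u,u}$ for some $z_{u,u}\in N_u$. Using Lemma \ref{basic.lem}.(3), we arrange that $x_u$ has exponent sum $-1$ in $z_{u,u}$.

Let $\widetilde y_v$, $v\in S\cup P\cup T$, be the words obtained once all of $P$ has been added.

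\medskip\noindent{\it (c) Evaluating the words.}
For $w\in X^n$, extend $g$ to $g_w:F_{S\cup P}\ra H$ by sending $x_{u(i,w_i)}$ to $a_i$ for $i\in[n]$, and all the other $x_u$, $u\in P$, to $1$. Put
$$Y_v(w)=g_w(\widetilde y_v)\quad(v\in S\cup T),\qquad Y_j(w)=g_w(\widetilde y_{u(j,w_j)})\quad(j\in[n]).$$
As $L/L_1$ is central in $H/L_1$, the image under $g_w$ of an element of $N_u$ depends modulo $L_1$ only on its exponent sum in $x_u$. So (\ref{first.equ}) and $g(W_j)=a_j$ give
\begin{equation}\label{start.equ}
Y_\nu(w)\in L_1\qquad\text{for all }\nu\text{ and }w.
\end{equation}

Consider the factors of the word that defines $Y_\nu(w)$. Those introduced on adding a prime other than $u(1,w_1),\ldots,u(n,w_n)$ are killed by $g_w$. For each $I$, all the words $\omega_{\nu,I,w'}$ that occur are killed except the one with $w'=w_{I\cup J_\nu}$, which has value $\xi_{\nu,I}(w)$.

At most $n$ of the factors $z_{v,u}$ remain. Factor all the words $z_{v,u}$ once and for all by Lemma \ref{bracket.lem}, ordering the sets $Q$ first according to the set of indices $i$ for which $Q$ contains some $u(i,t)$. A factor $z_Q$ is killed by $g_w$ unless $Q=\{u(i,w_i):i\in I\}$ for some $I\subseteq[n]$. For such $Q$ there are two cases. If $v\neq u$, then $g_w(z_Q)$ lies in $\gamma_{|I|+1}(L)$ and depends only on $w_{I\cup J_\nu}$. If $v=u$, then $\nu=j\in I$, and $g_w(z_Q)$ lies in $\gamma_{|I|}(L)$ and depends only on $w_I$.

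It follows that $Y_\nu(w)$ is a product, in an order independent of $w$, of:
\begin{itemize}
\item constants in $L$,
\item the functions $\xi_{\nu,I}(w)$, each occurring once, to which we assign the {\it level} $|I|$,
\item at most $n2^n$ further functions $\eta(w)$, each with a {\it level} $k\geq1$ such that $\eta$ has values in $\gamma_k(L)$ and depends on fewer than $k+|J_\nu|$ coordinates.
\end{itemize}

\medskip\noindent{\it (d) Selecting the primes.}
For $1\leq k\leq r$, let $Y_{\nu,k}(w)$ be the product obtained by omitting the $\xi_{\nu,I}$ of level at least $k$ and the $\eta$ of level greater than $k$. Since $\gamma_k(L)/\gamma_{k+1}(L)$ is central in $L/\gamma_{k+1}(L)$,
\begin{equation}\label{level.equ}
Y_\nu(w)\equiv Y_{\nu,k}(w)\prod_{|I|=k,\ I\cap J_\nu=\emptyset}\xi_{\nu,I}(w)\pmod{L_{k+1}}.
\end{equation}
Every factor of $Y_{\nu,k}$ depends on fewer than $k+|J_\nu|$ coordinates. By (\ref{span.equ}) we can choose elements $\sigma_{\nu,I}(w)\in C_I$, $|I|=k$, which depend only on the value $Y_{\nu,k}(w)$ and satisfy
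$$Y_{\nu,k}(w)\prod_{|I|=k,\ I\cap J_\nu=\emptyset}\sigma_{\nu,I}(w)\in L_{k+1}\qquad\text{whenever }Y_{\nu,k}(w)\in L_k.$$
For each $J$ the map $(\sigma_{\nu,I})_{I\cup J_\nu=J}$ is $(B,|J|)$-simple. Hence there is $w\in X^n$ with $\xi_{\nu,I}(w)=\sigma_{\nu,I}(w)$ for all $(\nu,I)$.

For this $w$, if $Y_\nu(w)\in L_k$, then $Y_{\nu,k}(w)\in L_k$ by (\ref{level.equ}), and therefore $Y_\nu(w)\in L_{k+1}$. Starting from (\ref{start.equ}) we get $Y_\nu(w)=1$ for all $\nu$. Put $u_i=u(i,w_i)$ and delete the other primes of $P$ by Lemma \ref{basic.lem}.(2). The resulting system satisfies (1). It satisfies (2) by our choice of $b_{vi}$ and $z_{u,u}$, since the words $\omega_{\nu,I,w}$ and $z_{v,u}$, $v\neq u$, lie in the commutator subgroup.
\end{proof}

\section{The ramification bound}

Fix generators $g_1,\ldots,g_d$ of $G$ and a series of normal subgroups of $G$
$$[G,G]=G_1\geq G_2\geq\ldots\geq G_{h+1}=1,$$
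where $G_i/G_{i+1}$ has class at most $r_i$, $r_i\geq1$. The proof of Theorem \ref{general.thm} has three steps. Step I provides $d$ primes which account for $G/G_1$. Step II passes from $G/G_i$ to $G/G_{i+1}$. Step III counts the primes for two choices of the series. The following notion is carried through the induction.

\begin{defn}
Let $S=S_0\sqcup S_1$ with $S_0=\{v_1,\ldots,v_d\}$. A realizable system on $S$ has {\it depth $i$} if:
\begin{enumerate}
\item the elements $x_v$, $v\in S_0$, and $y_v$, $v\in S_1$, generate $F_S$,
\item the epimorphism $\pi:F_S\ra G$ given by $\pi(x_{v_j})=g_j$ for $j=1,\ldots,d$ and $\pi(y_v)=1$ for $v\in S_1$ satisfies $\pi(y_v)\in G_i$ for all $v\in S_0\cup T$.
\end{enumerate}
\end{defn}

Note that a surjective endomorphism of the finite group $F_S$ is an automorphism. So the $|S|$ elements in (1) are free generators of $F_S$ in $\mV$, and $\pi$ exists and is unique.

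\subsection*{Step I} We begin with $d$ primes.

\begin{lem}\label{start.lem}
There is a system of depth $1$ with $S_1=\emptyset$.
\end{lem}
\begin{proof}
The trivial system on the empty set is realizable. Apply Proposition \ref{add.prop} $d$ times with $W=1$ and all $\beta_v=1$. Each time, use Lemma \ref{basic.lem}.(3) to make the exponent sum of $x_u$ in $y_u$ zero. Then every $y_v$ lies in $[F_{S_0},F_{S_0}]$, and hence $\pi(y_v)\in G_1$.
\end{proof}

\subsection*{Step II} Recall that $m=d+s(K)\geq|S_0\cup T|$. Let $n(r)$ be the least $n>r$ for which there is an $n\times m$ matrix over $\mZ/e$, any $n-r$ of whose rows generate $(\mZ/e)^m$. Such matrices are constructed in Step III. The point of the next proposition is that its cost does not depend on $|S_1|$.

\begin{prop}\label{layer.prop}
Let $1\leq i\leq h$. If there is a system of depth $i$ on $S_0\sqcup S_1$, then there is a system of depth $i+1$ on $S_0\sqcup S_1'$, where $|S_1'|=|S_1|+n(r_i)$.
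\end{prop}
\begin{proof}
Let $H=G/G_{i+1}$, $r=r_i$ and $n=n(r)$, and let $g:F_S\ra H$ be induced by $\pi$. List the elements $g(y_v)$, $v\in S_0\cup T$, as $\epsilon_1,\ldots,\epsilon_m$, adding trivial elements if necessary. Their normal closure $L$ lies in $G_i/G_{i+1}$, so it has class at most $r$. It contains every $g(y_v)$, since $g(y_v)=1$ for $v\in S_1$.

Let $(t_{jk})$ be a matrix as in the definition of $n(r)$, and put $a_j=\prod_k\epsilon_k^{t_{jk}}$. Any $n-r$ of the $a_j$ generate the nilpotent group $\langle\epsilon_1,\ldots,\epsilon_m\rangle$ modulo its commutator subgroup. Hence they generate this group, and they generate $L$ as a normal subgroup of $H$.

Apply Proposition \ref{correct.prop} and put $S_1'=S_1\cup\{u_1,\ldots,u_n\}$. We use part (2) of that proposition, working modulo $[F_{S'},F_{S'}]$. The elements $x_v$, $v\in S_0$, and $y_v'$, $v\in S_1$, generate the image of $F_S$, and the elements $y'_{u_j}$ then supply the $x_{u_j}$. As $F_{S'}$ is nilpotent, condition (1) of the definition holds for the new system. Let $\pi'$ be the corresponding map to $G$. Modulo $G_{i+1}$ it agrees with $g'$ on these generators, and hence everywhere. Since $g'$ kills all $y_v'$, the new system has depth $i+1$.
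\end{proof}

\subsection*{Step III} It remains to bound $n(r)$. The second estimate below is a weak form of the Gilbert--Varshamov bound.

\begin{lem}\label{code.lem}
One has $n(1)\leq m+1$, and $n(r)\leq3(m+r)$ for all $r\geq 1$.
\end{lem}
\begin{proof}
For $r=1$, take the standard basis of $(\mZ/e)^m$ together with its sum. In general let $n=3(m+r)$ and $p\mid e$. For a uniformly random $n\times m$ matrix over $\F_p$, the probability that some $n-r$ rows annihilate a common non-zero vector is at most
$$\binom nr p^m\,p^{-(n-r)}\leq2^n3^{-2(m+r)}=(8/9)^{m+r}<1.$$
So a suitable matrix exists modulo each $p\mid e$. A common lift of these matrices to $\mZ/e$ has the required property.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general.thm}]
By Lemma \ref{start.lem} and Proposition \ref{layer.prop}, there is a system of depth $h+1$ on a set $S$ with
$$|S|=d+\sum_{i=1}^hn(r_i).$$
Its epimorphism $\pi:F_S\ra G$ kills every $y_v$. By Lemma \ref{basic.lem}.(1), there is a tame $G$-extension of $K$, unramified outside $S$, in which all ramified primes have residue degree one.

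For the derived series we have $h=\ell-1$ and $r_i=1$. By Lemma \ref{code.lem} this gives $|S|\leq d+(m+1)(\ell-1)$.

Next take $G_i=\gamma_{2(m+1)^{i-1}}(G)$. Then $\gamma_{m+1}(G_i)\leq G_{i+1}$, so we may take $r_i=m$, and $n(m)\leq6m$. We have $G_{h+1}=1$ as soon as $(m+1)^h\geq c$. This gives $|S|\leq d+6m\lceil\log c/\log(m+1)\rceil$.
\end{proof}

We record some consequences for $p$-groups.

\begin{cor}
Let $p$ be odd and let $G$ be a non-trivial group of order $p^n$, with $d=d(G)$, derived length $\ell$ and class $c$. Then:
\begin{enumerate}
\item $\ram_\mQ(G)<(d+1)(1+\log_2n)$,
\item if $G$ is metabelian, then $\ram_\mQ(G)\leq2d+1$,
\item if $c\leq(d+1)^k$ for an integer $k$, then $\ram_\mQ(G)\leq(6k+1)d$,
\item $\ram_\mQ(G)$ is bounded in terms of $p$ and the coclass $n-c$,
\item for $j\geq(d+1)(\ell-1)$, the group $G\times(\mZ/p)^j$ has a tame realization over $\mQ$ with exactly $d+j$ ramified primes, which is the least possible number.
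\end{enumerate}
\end{cor}
\begin{proof}
Parts (1)--(3) follow from Theorem \ref{main.thm} and the inequalities $2^{\ell-1}\leq c\leq n$. For (4), we have $d\leq n-c+1$, and the derived length of a finite $p$-group is bounded in terms of $p$ and its coclass \cite{Sh}.

For (5), take a $G$-extension as in Theorem \ref{general.thm} and enlarge its set of ramified primes to a set $S$ of $d+j$ primes congruent to $1$ modulo $p$. The maximal elementary abelian $p$-extension of $\mQ$ unramified outside $S$ has rank $d+j$. It meets the $G$-extension in the fixed field of the Frattini subgroup of $G$, so the compositum has group $G\times(\mZ/p)^j$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BM} {\sc Boston, N., Markin, N.,} {\it The fewest primes ramified in a $G$-extension of $\mQ$.} Ann. Sci. Math. Qu\'ebec {\bf 33} (2009), 145--154.
\bibitem{CV} {\sc Cueto-Hern\'andez, A., Villa-Salvador, G. D.,} {\it Nilpotent extensions of number fields with bounded ramification.} Pacific J. Math. {\bf 196} (2000), no. 2.
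\bibitem{D} {\sc Demeio, J. L.,} {\it Solvable descent and the Grunwald problem for solvable groups.} arXiv:2604.18099.
\bibitem{GJ} {\sc Geyer, W.-D., Jarden, M.,} {\it Bounded realization of $l$-groups over global fields.} Nagoya Math. J. {\bf 150} (1998), 13--62.
\bibitem{HMR} {\sc Hajir, F., Maire, C., Ramakrishna, R.,} {\it On Ozaki's theorem realizing prescribed $p$-groups as $p$-class tower groups.} Algebra Number Theory {\bf 18} (2024), 771--786.
\bibitem{KLR} {\sc Khare, C., Larsen, M., Ramakrishna, R.,} {\it Constructing semisimple $p$-adic Galois representations with prescribed properties.} Amer. J. Math. {\bf 127} (2005), 709--734.
\bibitem{KNS} {\sc Kisilevsky, H., Neftin, D., Sonn, J.,} {\it On the minimal ramification problem for semiabelian groups.} Algebra Number Theory {\bf 4} (2010), 1077--1090.
\bibitem{KS} {\sc Kisilevsky, H., Sonn, J.,} {\it On the minimal ramification problem for $\ell$-groups.} Compos. Math. {\bf 146} (2010), 599--606.
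\bibitem{Ko} {\sc Koch, H.,} {\it Galois theory of $p$-extensions.} Springer, 2002.
\bibitem{MU} {\sc Markin, N., Ullom, S. V.,} {\it Minimal ramification in nilpotent extensions.} Pacific J. Math. {\bf 253} (2011), 125--143.
\bibitem{N} {\sc Neftin, D.,} {\it On semiabelian $p$-groups.} J. Algebra {\bf 344} (2011), 60--69.
\bibitem{NSW} {\sc Neukirch, J., Schmidt, A., Wingberg, K.,} {\it Cohomology of number fields.} Second edition, Springer, 2008.
\bibitem{P} {\sc Plans, B.,} {\it On the minimal number of ramified primes in some solvable extensions of $\mQ$.} Pacific J. Math. {\bf 215} (2004), 381--391.
\bibitem{R} {\sc Rabayev, D.,} {\it Upper bound on the number of ramified primes for odd order solvable groups.} arXiv:1611.04103.
\bibitem{Se} {\sc Serre, J.-P.,} {\it Topics in Galois theory.} Jones and Bartlett, 1992.
\bibitem{Sh} {\sc Shalev, A.,} {\it The structure of finite $p$-groups: effective proof of the coclass conjectures.} Invent. Math. {\bf 115} (1994), 315--345.
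\bibitem{Sm} {\sc Smith, A.,} {\it $2^\infty$-Selmer groups, $2^\infty$-class groups, and Goldfeld's conjecture.} arXiv:1702.02325.
\end{thebibliography}
\end{document}
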